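\documentclass[leqno,10pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\uni}{\mathbf{1}}
\newcommand{\DM}{\mathsf{DM}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\End}{\operatorname{End}}
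\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\QC}{\operatorname{QC}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{Phantom Motives, Fine Infinity-Categories and the Standard Conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that every complex Chow motive with zero cohomology is zero. We prove that the standard conjectures of Lefschetz and Hodge type then hold modulo numerical equivalence for all smooth projective complex varieties, and that mixed motives form a fine Tannakian infinity-category. Under the same assumption, the only obstruction to the Lefschetz standard conjecture itself, and to Kimura finiteness, is a derivation of degree one on cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Grothendieck's motivic Galois theory depends on the \emph{standard conjectures} \cite{Kl}, which assert that certain algebraic cycles exist. Iwanari \cite{Iw} found a route to Tannaka duality that needs neither these cycles nor a $t$-structure. He calls an object \emph{wedge-finite} if one of its exterior powers is invertible and the next is zero. A presentably symmetric monoidal stable $\infty$-category is \emph{fine} if its unit is compact and it is generated by wedge-finite objects and their duals. In characteristic zero, fine $\infty$-categories are those of the form $\QC^\otimes([\Spec A/G])$ with $G$ pro-reductive. He conjectured that Voevodsky's category $\DM^\otimes$ is fine \cite[Conjecture 1]{Iw}, and deduced this from the Kimura--O'Sullivan conjecture.

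In this paper we derive his conjecture, and a numerical form of Grothendieck's, from one vanishing statement.

\begin{Definition}
A Chow motive over $\CC$ with rational coefficients is a \emph{phantom} if its singular cohomology is zero. We write (P) for the assertion that every phantom is zero.
\end{Definition}

\begin{Remark}
The conservativity conjecture \cite{AySurvey} predicts that the Betti realization detects zero objects of $\DM_{gm}$. Assertion (P) is its restriction to pure motives. It follows from the Kimura--O'Sullivan conjecture \cite{Kim}. For the transcendental motive of a surface with $p_g=0$ it is Bloch's conjecture, for which see \cite{OAI}.
\end{Remark}

Let $N^p(X)$ denote the space of codimension $p$ cycles with rational coefficients modulo numerical equivalence. Our principal result is the following.

\begin{Theorem}[Standard conjectures modulo numerical equivalence]\label{numerical}
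Assume \textup{(P)}. Let $X$ be a connected smooth projective complex variety of dimension $n$, let $L$ be an ample class, and let $2p\le n$.
\begin{enumerate}
\item The map $L^{n-2p}:N^p(X)\to N^{n-p}(X)$ is bijective.
\item If $\alpha\in N^p(X)$ is nonzero and $L^{n-2p+1}\alpha=0$ in $N^{n-p+1}(X)$, then $(-1)^p\deg(L^{n-2p}\alpha^2)>0$.
\end{enumerate}
\end{Theorem}

Part (2) does not follow from the classical Hodge--Riemann relations, because a numerically primitive cycle is not known to be numerically equivalent to a homologically primitive one.

\begin{Theorem}[Fineness]\label{fine}
Assume \textup{(P)}. The $\infty$-category $\DM^\otimes$ of rational mixed motives over $\CC$ is fine. It has a set of wedge-finite generators whose realizations lie in degree zero. In particular $\DM^\otimes\simeq\QC^\otimes([\Spec A/G])$ for a pro-reductive group $G$ acting on a commutative differential graded $\QQ$-algebra $A$.
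\end{Theorem}

We also determine what separates Theorem~\ref{numerical} from the standard conjectures for singular cohomology. Recall that $B(X)$ is the assertion that the dual Lefschetz operator $\Lambda$ on $H^*(X,\QQ)$ is algebraic. Over $\CC$, its validity for all $X$ implies all the standard conjectures \cite{Kl}.

\begin{Definition}
A linear map $d:H^*(X,\QQ)\to H^{*+1}(X,\QQ)$ acts on each $H^*(X^r,\QQ)$ by the graded Leibniz rule. Let $\dd(X)$ be the space of those $d$ which annihilate all algebraic classes on all $X^r$. It is a Hodge structure of weight one.
\end{Definition}

\begin{Theorem}[The obstruction]\label{obstruction}
Assume \textup{(P)}. For a connected smooth projective complex variety $X$, the following are equivalent:
\begin{enumerate}
\item $B(X)$ holds.
\item The Chow motive of $X$ is Kimura finite.
\item The sum of the even K\"unneth projectors of $X$ is algebraic.
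\item $\dd(X)=0$.
\item $\dd(X)$ has no nonzero Hodge substructure all of whose elements have square zero.
\end{enumerate}
\end{Theorem}

For instance, (P) implies $B(X)$ and Kimura finiteness for all threefolds with $h^{3,0}=0$ (Corollary~\ref{threefold}).

These three theorems are conditional. We do not prove (P), so Iwanari's conjecture remains open. Nor have we been able to exclude the derivations in Theorem~\ref{obstruction} for every $X$. Except for condition (2) of that theorem, we use (P) only to know that the anti-invariant motives of certain double covers are Kimura finite (Lemma~\ref{double}).

\vspace{2mm}

The difficulty is to obtain cycles from a vanishing statement. We regard the algebraic classes on the powers of $X$ and its linear sections as one point $z$ in a representation of a product of general linear groups. An unconditional theorem of invariant theory (Theorem~\ref{invariant}) says that if the orbit of $z$ is closed and no odd endomorphism annihilates $z$, then every even tensor fixed by the stabilizer of $z$ is obtained from $z$ by contractions. In our situation such a tensor is algebraic.

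To prove that the orbit is closed, we degenerate a double cover of $X$ to two copies of $X$. This turns (P) into identities between correspondences, which force hard Lefschetz at every point of the orbit closure. The Hodge--Riemann relations and the Kempf--Ness theorem then apply. If an odd derivation $d$ remains, it satisfies the K\"ahler identities, and the cohomology of $d$ is a smaller theory with the same positivity. Repeating this, we arrive at numerical equivalence.

\vspace{2mm}

We now describe earlier work. Beilinson \cite{Be} deduced the standard conjectures in characteristic zero from the existence of a motivic $t$-structure. The closest result to ours is due to Bondarko \cite{Bo}. Assuming conservativity on all of $\DM_{gm}$, he shows that suitable mixed motives are Kimura finite, and deduces that numerical motives are Kimura finite. Under that stronger assumption, Theorem~\ref{fine} is close to his argument. The idea of taking nearby cycles of Kimura finite motives comes from Ayoub's work on Schur finiteness \cite{AyVan}. We treat generic divisors as Voisin does in \cite{Vo}. The study of a rigid tensor category through an affine scheme with an action of a general linear group or supergroup is due to O'Sullivan \cite{OS}. Taking cohomology of an odd derivation is the construction of Duflo and Serganova \cite{DS}, and the operator in Lemma~\ref{average} is familiar from the theory of Lie superalgebras (cf.\ \cite{Go}).

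\vspace{2mm}

Section 2 collects the facts on motives that we need. In Section 3 we study the degeneration, prove Theorem~\ref{fine}, and derive the identities. Section 4 contains the invariant theory and is independent of the rest. In Section 5 we prove that the orbit is closed and analyze odd derivations. Section 6 completes the proofs of Theorems~\ref{numerical} and~\ref{obstruction} and gives examples.

\vspace{2mm}

{\it Convention and notation.} Chow groups and motives have rational coefficients. All ground fields are assumed to be embeddable in $\CC$; this class is stable under finitely generated extensions. Graded and super vector spaces carry the Koszul sign rule.
\begin{itemize}
\item $\Chow(F)$: contravariant Chow motives over $F$, with motives $h(X)$ and Lefschetz motive $\LL$. We omit Tate twists when composing correspondences.
\item $L$: a very ample line bundle, and also the correspondence given by multiplication by $c_1(L)$.
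\item $f_{(l)}=1\otimes\cdots\otimes f\otimes\cdots\otimes 1$, with $f$ in the $l$-th place.
\item $e_N^n=\sum_{\sigma\in\Sigma_N}\operatorname{sign}(\sigma)^{n+1}\sigma$. It kills $W^{\otimes N}$ if $W$ is a super vector space of pure parity $n$ and $N>\dim W$. If a vector $\alpha$ has parity $n+1$, then $e^n_N\alpha^{\otimes N}=N!\,\alpha^{\otimes N}$.
\end{itemize}

\section{Preliminaries on motives and generic divisors}

\subsection{Two lemmas}

\begin{Lemma}\label{double}
Assume \textup{(P)}. Let $X$ be smooth and projective of pure dimension $n$ over $F$. Let $X'\to X$ be a double cover branched along a smooth ample divisor $B$, with involution $\tau$. Let $V$ be the image of $(1-\tau)/2$ in $h(X')$. Then $e_N^n=0$ on $V^{\otimes N}$ for large $N$.
\end{Lemma}

\begin{proof}
Extension of the ground field is injective on Chow groups, so we may take $F=\CC$. Let $\kappa$ be the rank one local system on $X-B$ defined by the cover. Its monodromy around $B$ is $-1$, so
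\[
H^*(V)=H^*_c(X-B,\kappa)=H^*(X-B,\kappa).
\]
Since $X-B$ is affine, this lies in degree $n$. For $N>\dim H^n(V)$, the image of the idempotent $e^n_N/N!$ in $V^{\otimes N}$ is therefore a phantom.
\end{proof}

Let $S$ be smooth and projective over $F$, and let $A$ be a finite-dimensional vector space with a surjection from $A\otimes\mathcal O_S$ onto a line bundle. Let $K$ be the function field of the affine space $A$. The \emph{generic divisor} $\iota:D\to S_K$ is the zero scheme of the generic section. It is smooth by Bertini's theorem.

\begin{Lemma}\label{generic}
Let $T$ be smooth and projective over $F$. Then $\CH(T)\to\CH(T_K)$ is bijective, and the restriction $\CH(S\times T)\to\CH(D\times_KT_K)$ is surjective.
\end{Lemma}

\begin{proof}
The first assertion is invariance under purely transcendental extensions. The universal zero scheme $\mathcal D\subset S\times A$ is a vector bundle over $S$. Hence $\CH(S\times T)=\CH(\mathcal D\times T)$, and this group surjects onto the Chow group of the generic fiber over $A$.
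\end{proof}

\subsection{Weight complexes and nearby cycles}

For a projective scheme $p:S\to\Spec F$ put $h(S)=p_*\uni\in\DM_{gm}(F)$. This embeds $\Chow(F)$ in $\DM_{gm}(F)$, with $\LL=\uni(-1)[-2]$. Bondarko's weight complex functor $\DM_{gm}(F)\to K^b(\Chow(F))$ is exact, is the identity on Chow motives, and is symmetric monoidal \cite{Ao}.

Let $R=F[t]_{(t)}$. We denote the generic and special fibers of an $R$-scheme by subscripts $\eta$ and $0$. We use the following properties of Ayoub's nearby cycle functors; see \cite[\S\S3.3, 3.5]{AySix} and \cite[\S10]{AyEt}.
\begin{enumerate}
\item[(N1)] There is an exact symmetric monoidal functor $\Psi:\DM_{gm}(F(t))\to\DM_{gm}(F)$. The $\ell$-adic realizations of $M$ and $\Psi M$ have isomorphic cohomology as graded vector spaces.
\item[(N2)] For a projective $R$-scheme $\XX$ there is a morphism $\uni\to\Psi_{\XX}\uni$ of motives over $\XX_0$, invertible where $\XX$ is smooth over $R$. Its direct image is a morphism $\mathrm{sp}:h(\XX_0)\to\Psi h(\XX_\eta)$, natural in $\XX$.
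\item[(N3)] Suppose that $\XX$ is strictly semistable. Let $D$ be a component of $\XX_0$, and let $j:D^\circ\to D$ be the complement of the other components. Then $(\Psi_\XX\uni)|_D\to j_*j^*((\Psi_\XX\uni)|_D)=j_*\uni$ is invertible.
\end{enumerate}

\section{A degeneration of double covers}

Throughout this Section we assume (P). Let $X$ be smooth, projective and geometrically connected of dimension $n\ge1$ over $F$. Let $i:Y\to X$ be the smooth zero scheme of a nonzero section $s$ of $L$. Choose a section $u$ of $L^{\otimes2}$ whose zero scheme is a smooth divisor transversal to $Y$, and put $Z=\{s=u=0\}$. Let $\widetilde X$ be the blow-up of $X$ along $Z$. It contains $Y$ as the strict transform. Consider
\[
\XX=\{w^2=s^2+tu\}
\]
in the total space of $L$ over $X_R$. Its generic fiber is a double cover as in Lemma~\ref{double}. Write $h(\XX_\eta)=h(X_\eta)\oplus V$, and fix $N$ such that $e^n_N=0$ on $V^{\otimes N}$.

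\begin{Lemma}\label{triangle}
Let $h(\widetilde X,Y)$ be the fiber of the restriction $r:h(\widetilde X)\to h(Y)$. There is an exact triangle
\[
h(\widetilde X,Y)\to\Psi V\to h(Y)\otimes\LL[1].
\]
\end{Lemma}

\begin{proof}
With $a=w-s$ and $b=w+s$, the equation of $\XX$ is $ab=tu$. Let $\XX'$ be the blow-up of the ideal $(a,t)$. This ideal is locally principal away from $Z\subset\XX_0$. Near $Z$, the functions $a,b,u$ are part of a coordinate system on the total space of $L$, and $\XX'$ has the two charts
\[
a=ta',\ u=a'b\qquad\text{and}\qquad t=at',\ b=t'u.
\]
Thus $\XX'$ is strictly semistable, and $\XX'_0=X\cup_Y\widetilde X$.

By (N2), the cone of $\uni\to\Psi_{\XX'}\uni$ is supported on $Y$. By (N3) for the component $X$ and purity, it is $i_*\uni(-1)[-1]$. So the cone of $\mathrm{sp}:h(\XX'_0)\to\Psi h(\XX_\eta)$ is $h(Y)\otimes\LL[1]$.

Apply the naturality of $\mathrm{sp}$ to $\XX'\to X_R$. The composite $h(X)\to h(\XX_0')\to\Psi h(\XX_\eta)$ then has cone $\Psi V$. Its first map is split by restriction to the component $X$, so it has cone $h(\widetilde X,Y)$. The octahedral axiom gives the triangle.
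\end{proof}

\begin{proof}[Proof of Theorem~\ref{fine}]
Take $F=\CC$. By (N1), $\wedge^N(\Psi V[n])=0$, and the realization of $\Psi V[n]$ lies in degree zero. This object is dualizable and $\End(\uni)=\QQ$, so it is wedge-finite by \cite[Proposition 6.1]{Iw}. Let $\mathcal T$ be the thick subcategory generated by the Tate twists of $\uni$ and of all these objects. By Lemma~\ref{triangle} and induction on $n$, it contains $h(\widetilde X)$, and hence its direct summand $h(X)$. Thus $\mathcal T=\DM_{gm}$, and the objects $\Psi V[n]$ together with $\uni(1)$ are wedge-finite generators. The unit of $\DM$ is compact. The last assertion is \cite[Theorem 1.5]{Iw}.
\end{proof}

The rest of the paper uses the degeneration only through the following identities. They involve no varieties other than $X$ and $Y$.

\begin{Proposition}\label{identities}
Each of the following holds for some $N\ge1$ and some correspondences $a_l,b_l$ defined over $F$. In the third we assume $n\ge2$.
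\begin{align}
e^n_N&=\textstyle\sum_l\big(a_l\circ L_{(l)}+L_{(l)}\circ b_l\big)&&\text{on }h(X)^{\otimes N},\label{I1}\\
e^{n-1}_N&=\textstyle\sum_l\big(i^*_{(l)}\circ a_l+L_{(l)}\circ b_l\big)&&\text{on }h(Y)^{\otimes N},\label{I2}\\
e^n_N\circ L^{\otimes N}&=\textstyle\sum_l\big((Li^*)_{(l)}\circ a_l+L^2_{(l)}\circ b_l\big)&&\text{on }h(Y)^{\otimes N}.\label{I3}
\end{align}
\end{Proposition}

\begin{proof}
By Lemma~\ref{generic}, it suffices to prove each identity after a purely transcendental extension of $F$.

For \eqref{I1}, take $s$ generic and put $U=X-Y$. The open subscheme $\mathcal U=\{w\ne0\}$ of $\XX$ is smooth over $R$. Its special fiber consists of two copies of $U$, exchanged by $\tau$. The cycle $e_N^n\circ(1-\tau)^{\otimes N}$ is a combination of graphs of automorphisms, and it vanishes in $\CH(\mathcal U_\eta^{2N})$. Specialize it \cite[\S20.3]{Fu} and restrict to one copy of $U$ in every factor. All graphs involving $\tau$ disappear, so $e_N^n=0$ in $\CH(U^{2N})$. By the localization sequence, $e^n_N$ is a sum of direct images of cycles on the varieties $X^{l-1}\times Y\times X^{2N-l}$. By Lemma~\ref{generic}, each of these cycles is restricted from $X^{2N}$. Its direct image is therefore divisible by the class $L$ on the $l$-th factor. This is \eqref{I1}.

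For \eqref{I2}, keep the given $Y$ and take $u$ generic. By Lemma~\ref{triangle}, the weight complex of $\Psi V$ has the form
\[
C=\big[\,h(Y)\otimes\LL\to h(\widetilde X)\xrightarrow{\ r\ }h(Y)\,\big]
\]
in degrees $-1,0,1$. The action of $e^n_N$ on $C^{\otimes N}$ is null-homotopic. On the top term $h(Y)^{\otimes N}$ it is $e_N^{n-1}$, because $h(Y)$ is in odd degree. A null-homotopy therefore gives $e^{n-1}_N=\sum_lr_{(l)}\circ c_l$. In the decomposition $h(\widetilde X)=h(X)\oplus(h(Z)\otimes\LL)$, the components of $r$ are $i^*$ and the direct image $\iota_*$ along $\iota:Z\to Y$. Now $Z$ is a generic divisor on $Y$. By Lemma~\ref{generic}, the component of $c_l$ with values in $Y^{l-1}\times Z\times Y^{N-l}$ factors through $\iota^*_{(l)}$. Since $\iota_*\iota^*=2L$, we obtain \eqref{I2}.

For \eqref{I3}, let $i':Y'\to X$ be the generic hyperplane section, and let
\[
k:Y\cap Y'\to Y,\qquad k':Y\cap Y'\to Y'
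\]
be the inclusions. Identity \eqref{I2} for the hyperplane section $k'$ of $Y'$ reads
\[
e_N^{n-2}=\textstyle\sum_l\big(k'^*_{(l)}\circ a_l+L_{(l)}\circ b_l\big).
\]
Compose with $(k^*)^{\otimes N}$ on the right and with $k_*^{\otimes N}$ on the left. The left side becomes $e^n_N\circ L^{\otimes N}$. The $l$-th term on the right becomes
\[
(k_*k'^*)_{(l)}\circ a_l'+(k_*L)_{(l)}\circ b'_l,
\]
where $a'_l$ is a cycle on $Y'\times Y^{2N-1}$ and $b'_l$ is a cycle on $(Y\cap Y')\times Y^{2N-1}$. By Lemma~\ref{generic}, they factor through $i'^*_{(l)}$ and $k^*_{(l)}$ respectively. Finally $k_*k'^*i'^*=Li^*$ and $k_*Lk^*=L^2$.
\end{proof}

\section{Invariant tensors at a closed orbit}

Let $H_0,\dots,H_n$ be finite-dimensional complex super vector spaces. Put
\[
\gl=\bigoplus_j\gl(H_j),\qquad \GG=\prod_j\GL(H_j^{\ev})\times\GL(H_j^{\odd}).
\]
A \emph{tensor space} is a finite tensor product of copies of the $H_j$ and $H_j^\vee$. The Lie superalgebra $\gl$ acts on it by derivations. Let $E$ be a finite direct sum of tensor spaces, and let $z\in E^{\ev}$. We say that a tensor is \emph{generated by $z$} if it is obtained from the components of $z$ and the identity tensors by tensor products, permutations, contractions and linear combinations. The purpose of this Section is to prove:

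\begin{Theorem}\label{invariant}
Suppose that the orbit $\GG z$ is closed and that no nonzero odd element of $\gl$ annihilates $z$. Then every even tensor fixed by the stabilizer $G$ of $z$ in $\GG$ is generated by $z$.
\end{Theorem}

Write $\gl^{\odd}=\nn^+\oplus\nn^-$, where $\nn^+=\bigoplus\Hom(H_j^{\odd},H_j^{\ev})$ and $\nn^-=\bigoplus\Hom(H_j^{\ev},H_j^{\odd})$. These are abelian subalgebras, dual to each other as representations of $\GG$. Choose bases $x_1,\dots,x_m$ of $\nn^+$ and $y_1,\dots,y_m$ of $\nn^-$, and put
\[
v=y_1\cdots y_mx_1\cdots x_m\in U(\gl).
\]

\begin{Lemma}\label{average}
If an element $f$ of a $\gl$-module is annihilated by $\gl^{\ev}$, then $vf$ is annihilated by $\gl$.
\end{Lemma}

\begin{proof}
The element $x_1\cdots x_mf$ is annihilated by $\nn^+$, and $\gl^{\ev}$ acts on it by the character of $\wedge^m\nn^+$. Let $M$ be the module induced from this character of $\gl^{\ev}\oplus\nn^+$. It is free of rank one over $\wedge\nn^-$. It suffices to show that its element $b=y_1\cdots y_m\otimes1$ is invariant.

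Both $\nn^-$ and $\gl^{\ev}$ annihilate $b$. Hence $\nn^-\nn^+b=0$, and it follows that $(\wedge^{>0}\nn^+)b$ is a submodule of $M$. It lies in $\wedge^{<m}\nn^-$. But every nonzero $\wedge\nn^-$-submodule of $M$ contains $b$. Thus $\nn^+b=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{invariant}]
Let $T$ be a tensor space and let $\theta\in T^{\ev}$ be fixed by $G$. By hypothesis,
\[
\zeta=y_1z\wedge\cdots\wedge y_mz\wedge x_1z\wedge\cdots\wedge x_mz
\]
is a nonzero element of the ordinary exterior power $\wedge^{2m}E^{\odd}$. It is fixed by $G$, since $\GG$ acts trivially on $\wedge^{2m}\gl^{\odd}$. The group $G$ is reductive by Matsushima's theorem \cite{Ma}. So there is a $G$-invariant $\varphi\in\wedge^{2m}(E^{\odd})^\vee$ with $\varphi(\zeta)\neq0$.

The rule $gz\mapsto g(\varphi\otimes\theta)$ defines an equivariant morphism on $\GG z\simeq\GG/G$. Since the orbit is closed and $\GG$ is reductive, it extends equivariantly to $E^{\ev}$. We obtain a $\GG$-invariant element
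\[
f\in\CC[E^{\ev}]\otimes\wedge^{2m}(E^{\odd})^\vee\otimes T\subset\Sym(E^\vee)\otimes T,
\]
where $\Sym(E^\vee)$ is the free supercommutative algebra. By Lemma~\ref{average}, $vf$ is $\gl$-invariant.

We evaluate $vf$ at $z$, setting the odd coordinates to zero. The action of an odd element $D\in\gl$ on $\Sym(E^\vee)\otimes T$ has components of exterior degree $-1$, $0$ and $1$. The first is $\CC[E^{\ev}]$-linear, and at a point $e\in E^{\ev}$ it is contraction with $De$, up to sign. To pass from exterior degree $2m$ to $0$, each of the $2m$ factors of $v$ must act by this component. Therefore $(vf)(z)$ is a nonzero multiple of $\varphi(\zeta)\theta$.

The homogeneous components of $vf$ are $\gl$-equivariant maps $E^{\otimes r}\to T$. By the first fundamental theorem for general linear superalgebras \cite{Se}, \cite{BR}, every equivariant map between tensor spaces is a linear combination of composites of permutations, contractions and insertions of identity tensors. Applying these maps to $z^{\otimes r}$, we see that $\theta$ is generated by $z$.
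\end{proof}

\section{Polarized realizations}

\subsection{Definitions}
From now on we assume (P). Fix a connected smooth projective complex variety $X$, a very ample $L$, and a flag
\[
X=X_n\supset X_{n-1}\supset\cdots\supset X_0
\]
of smooth hyperplane sections. Each inclusion is denoted by $i$. Let $\mathcal A\subset\Chow(\CC)$ be the full subcategory of finite sums of Tate twists of motives of products of the $X_j$.

\begin{Definition}
A \emph{realization} is a $\QQ$-linear symmetric monoidal functor $\omega$ from $\mathcal A$ to finite-dimensional $\ZZ$-graded complex vector spaces, together with an identification of $\omega(\LL)$ with $\CC$ in degree $2$. We write $H_j=\omega(h(X_j))$.
\end{Definition}

A cycle on a product of the $X_j$ has a class in the corresponding tensor product of the $H_j$. We call these the \emph{cycle classes}. The diagonal gives a perfect graded symmetric pairing $\langle\,,\rangle:H_j^k\times H_j^{2j-k}\to\CC$. The maps $i_*$ and $i^*$ are transposes of each other, and both $i_*i^*$ and $i^*i_*$ equal $L$.

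\begin{Lemma}\label{parity}
Every realization has the following properties for $1\le j\le n$.
\begin{enumerate}
\item If $\alpha\in H_j$ has parity $j-1$ and $L\alpha=0$, then $\alpha\in LH_j$.
\item If $\beta\in H_{j-1}$ has parity $j$, then $\beta\in i^*H_j+LH_{j-1}$.
\item If $j\ge2$, then $LH_{j-1}\subset Li^*H_j+L^2H_{j-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Apply \eqref{I1} to $\alpha^{\otimes N}$. It shows that $N!\,\alpha^{\otimes N}$ vanishes in $(H_j/LH_j)^{\otimes N}$, which proves (1). In the same way \eqref{I2} gives (2), and \eqref{I3} gives (3) in parity $j-1$. In parity $j$, (3) follows from (2).
\end{proof}

Put $\epsilon_k=(-1)^{k(k-1)/2}$. An element $\alpha\in H^k_j$ with $k\le j$ is \emph{primitive} if $L^{j-k+1}\alpha=0$.

\begin{Definition}
A realization is \emph{polarized} if it satisfies the following conditions.
\begin{enumerate}
\item[(a)] $L^{j-k}:H_j^k\to H_j^{2j-k}$ is bijective for $k\le j$.
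\item[(b)] $i^*:H_j^k\to H^k_{j-1}$ is bijective for $k<j-1$.
\item[(c)] The $H_j$ carry antilinear graded automorphisms $J$, with $J^2=(-1)^k$ in degree $k$, whose tensor products fix all cycle classes. Moreover $\epsilon_k\langle L^{j-k}\alpha,J\alpha\rangle>0$ for every nonzero primitive $\alpha\in H^k_j$.
\end{enumerate}
\end{Definition}

\begin{Example}\label{betti}
Singular cohomology is polarized. For $\alpha\in H^{p,q}$, take $J\alpha=(\sqrt{-1})^{p-q}\,\overline\alpha$.
\end{Example}

Fix a polarized realization. By (a), $L$ extends to an $\mathfrak{sl}_2$-triple with lowering operator $\Lambda$, for which $H^k_j$ has weight $k-j$. Conditions (a) and (b) imply, in the usual way, that $H_j^k=0$ for $k<0$ and that
\begin{equation}\label{split}
H_{j-1}=i^*H_j\oplus\Ker i_*,\qquad \Ker i_*\subset H_{j-1}^{j-1}.
\end{equation}
A Weyl element $w\in\mathrm{SL}_2$ acts by
\[
w(L^a\alpha/a!)=(-1)^aL^{j-k-a}\alpha/(j-k-a)!\qquad(\alpha\in H_j^k\text{ primitive}).
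\]
For $x,y\in H_j^m$ put
\[
S(x,y)=\epsilon_m\langle x,wy\rangle,\qquad (x,y)=S(x,Jy),
\]
and let different degrees be orthogonal. Since $\epsilon_{k+2a}=(-1)^a\epsilon_k$, condition (c) says that $(\,,)$ is a Hermitian inner product. The operator $J$ commutes with $\mathfrak{sl}_2(\QQ)$ and satisfies $\langle Jx,Jy\rangle=\overline{\langle x,y\rangle}$, so it is antiunitary.

\subsection{The orbit is closed}
We use the notation of Section 4. Let $G\subset\GG$ be the stabilizer of all cycle classes, and let $\g=\bigoplus_m\g_m\subset\gl$ be their annihilator, graded by degree. Elements of $G$ and $\g$ preserve the pairings, and so they commute with all correspondences.

Choose a finite list $z\in E^{\ev}$ consisting of the pairings on the $H_j$ and of homogeneous cycle classes. We require it to contain the classes of the diagonals, of the graphs of the inclusions $i$, of $L$, and of the correspondences in \eqref{I1} and \eqref{I2} for each pair $(X_j,X_{j-1})$. By noetherianity we can also require that its stabilizer be $G$ and its annihilator be $\g$.

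\begin{Proposition}\label{closed}
The orbit $\GG z$ is closed.
\end{Proposition}

\begin{proof}
Let $\Gamma=\prod_{j,k}\GL(H^k_j)$. A point $z'$ of the closure $\overline{\Gamma z}$ defines pairings and operators $L,i^*,i_*$ on the same graded spaces $H_j$. Every equivariant polynomial identity satisfied by $z$ is satisfied by $z'$. Thus the pairings are perfect, $i_*$ is the transpose of $i^*$, and $i_*i^*=L=i^*i_*$. The identities \eqref{I1} and \eqref{I2} also persist, and with them Lemma~\ref{parity} (1) and (2).

We first show that $z'$ satisfies (a). We use induction on $j$, the case $j=0$ being clear, and for fixed $j$ ascending induction on $k<j$. Recall that $\dim H_j^k=\dim H^k_{j-1}$ for $k<j-1$. By induction, $L^{j-k+2}$ is injective on $H_j^{k-2}$, and hence $i^*$ is bijective there.

Suppose that $k\equiv j \pmod 2$. Lemma~\ref{parity} (2) gives
\[
H^k_{j-1}=i^*H^k_j+Li^*H_j^{k-2}=i^*H_j^k,
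\]
so $i^*$ is bijective on $H_j^k$. Suppose instead that $k\equiv j-1\pmod 2$. If $\alpha\in H_j^k$ and $L\alpha=0$, then $\alpha=L\gamma$ by Lemma~\ref{parity} (1). As $L^2\gamma=0$, we get $\gamma=0$. So $L$, and hence $i^*$, is injective on $H_j^k$. This settles the case $k=j-1$. For $k<j-1$ we have shown in both cases that $i^*$ is bijective on $H_j^k$. Its transpose is then bijective too, and so is $L^{j-k}=i_*L^{j-1-k}i^*$.

Next we show that $\Gamma z$ is closed. On the locus where (a) holds, the Lefschetz decomposition depends algebraically on $L$. Hence the formula for $S$ defines nondegenerate forms $S_{z'}$, which depend algebraically and $\Gamma$-equivariantly on $z'\in\overline{\Gamma z}$. Extend them to duals and tensor products, and define an equivariant morphism
\[
\Theta:\overline{\Gamma z}\to E^\vee,\qquad \Theta(z')=S_{z'}(-,z').
\]
Since $Jz=z$, the linear form $\Theta(z)$ is $(-,z)$. For $\gamma\in\Gamma$ we therefore have
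\[
\|\gamma z\|^2+\|\gamma\Theta(z)\|^2\ge2\,|(\gamma\Theta(z))(\gamma z)|=2\|z\|^2=\|z\|^2+\|\Theta(z)\|^2 .
\]
So the vector $(z,\Theta(z))\in E\oplus E^\vee$ has minimal length in its $\Gamma$-orbit. By Kempf--Ness \cite{KN}, that orbit is closed. Its inverse image under $z'\mapsto(z',\Theta(z'))$ is $\Gamma z$, which is thus closed.

Finally we use a theorem of Luna \cite{Lu}: if a reductive subgroup of a reductive group fixes a point of a representation, and the orbit of that point under the centralizer of the subgroup is closed, then its whole orbit is closed. Let $c(t)\in\GG$ act by $t^k$ in degree $k$. Let $\mathbb G_m$ act by $t^{-\deg z_l}$ on the summand of $E$ containing the component $z_l$. The torus $\{(c(t),t)\}\subset\GG\times\mathbb G_m$ fixes $z$, and its centralizer is $\Gamma\times\mathbb G_m$. The orbits of $z$ under this centralizer and under $\GG\times\mathbb G_m$ are $\Gamma z$ and $\GG z$ respectively. The Proposition follows.
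\end{proof}

\subsection{Odd derivations}
Let $d\in\g$ be homogeneous of odd degree with $d^2=0$. Each $\omega(M)$ is then a complex, functorially in $M$. By the K\"unneth formula,
\[
\omega_d(M)=\Ker d/\operatorname{Im}d
\]
is again a realization.

\begin{Proposition}\label{structure}
The following hold.
\begin{enumerate}
\item The group $G$ is reductive and preserves the grading. Any two odd elements of $\g$ anticommute.
\item Every odd element of $\g$ has degree one.
\item The restriction $\g_1\to\End(H_n)$ is injective.
\end{enumerate}
\end{Proposition}

\begin{proof}
(1) Reductivity follows from Proposition~\ref{closed} and \cite{Ma}. By (a), the filtration by the subspaces $H_j^{\ge k}$ is the monodromy filtration of the nilpotent operator $L$, so $G$ preserves it. The elements of $G$ that act trivially on its graded pieces form a normal unipotent subgroup, which must be trivial. The cocharacter $c$ normalizes $G$, and $c(t)gc(t)^{-1}g^{-1}$ lies in this subgroup for each $g\in G$. Thus $G$ preserves the grading. In particular $\g^{\ev}=\operatorname{Lie}G$ lies in degree zero. An element of $\g_m$ commutes with $L$, so it is a highest weight vector of weight $m$. Hence $\g_m=0$ for $m<0$. The bracket of two odd elements is even and has components of positive degree only, so it vanishes.

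(2) Let $d\in\g_m$ with $m\ge3$ odd. It vanishes on $H_0$. Suppose that it vanishes on $H_{j-1}$ but not on $H_j$. Then $dL=Ld=0$ on $H_j$, since $L=i_*i^*$. Hence there are primitive elements $\alpha,\alpha'\in H_j$ with $\langle d\alpha,\alpha'\rangle=\pm\langle\alpha,d\alpha'\rangle\ne0$. Their degrees add up to $2j-m$. We may thus assume that $\alpha$ has degree $k\le j-2$; in particular $j\geq2$.

Let $A=i^*(\Ker d)\subset H_{j-1}$. This is the image of $i^*$ in the realization $\omega_d$. It contains $LH_{j-1}=i^*i_*H_{j-1}$, since $di_*=0$. Lemma~\ref{parity} (3) for $\omega_d$ gives
\[
LH_{j-1}\subset LA+L^2H_{j-1}=LA.
\]
So $Li^*\alpha=Li^*\alpha_1$ for some $\alpha_1\in H_j^k$ with $d\alpha_1=0$. But $i_*Li^*=L^2$ is injective on $H_j^k$. Hence $d\alpha=0$, a contradiction.

(3) Suppose that $d\in\g_1$ vanishes on $H_j$. Then it vanishes on $i^*H_j$. It also preserves $\Ker i_*$, which lies in a single degree. By \eqref{split}, it vanishes on $H_{j-1}$.
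\end{proof}

For $d\in\g_1$ put $d^c=J^{-1}dJ\in\g_1$. Let $d^*$ be the adjoint of $d$ for $(\,,)$, and put $\Delta_d=dd^*+d^*d$.

\begin{Proposition}\label{kahler}
For $d\in\g_1$, we have $\Delta_d=\Delta_{d^c}$, and the realization $\omega_d$ is polarized.
\end{Proposition}

\begin{proof}
Let $x$ have degree $m$ and $y$ degree $m+1$. We have $\langle dx,-\rangle=-(-1)^m\langle x,d-\rangle$ and $\epsilon_{m+1}=(-1)^m\epsilon_m$. Hence
\[
(dx,y)=-\epsilon_m\langle x,dwJy\rangle=(x,-w^{-1}d^cw\,y).
\]
Since $d^c$ is a highest weight vector of weight one, this says that
\[
d^*=\delta\,[\Lambda,d^c]
\]
for a sign $\delta$ that does not depend on $d$. As $(d^c)^c=-d$, we also have $(d^c)^*=-\delta[\Lambda,d]$.

In what follows, brackets are supercommutators. By Proposition~\ref{structure}, $[d,d^c]=0$. Applying $\operatorname{ad}\Lambda$ gives $[d,[\Lambda,d^c]]=-[d^c,[\Lambda,d]]$, that is, $\Delta_d=\Delta_{d^c}$. Since $J$ is antiunitary, $\Delta_{d^c}=J^{-1}\Delta_dJ$, so $\Delta_d$ commutes with $J$. Moreover
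\[
[L,\Delta_d]=\delta[d,[L,[\Lambda,d^c]]]=\delta[d,d^c]=0.
\]
Having degree zero, $\Delta_d$ therefore commutes with $\mathfrak{sl}_2$.

The orthogonal projection $\pi$ onto $\Ker\Delta_d$ is a map of complexes, for the zero differential on the target, and it identifies $\omega_d(h(X_j))$ with $\Ker\Delta_d\subset H_j$. Under this identification, $L$ and the pairing are obtained by restriction, and a cycle class $\xi$ becomes $(\pi\otimes\cdots\otimes\pi)\xi$. As $\pi$ commutes with $J$ and $\mathfrak{sl}_2$, conditions (a) and (c) hold for $\omega_d$. Finally, the map of complexes $i^*:H_j\to H_{j-1}$ is bijective in degrees less than $j-1$ and injective in degree $j-1$. It is thus bijective on cohomology in degrees less than $j-1$, which is (b).
\end{proof}

\section{The standard conjectures and examples}

\subsection{Proofs of the main results}

\begin{Proposition}\label{full}
Consider a polarized realization with $\g_1=0$. Then the cycle classes span the even $G$-invariants in every tensor product of the $H_j$. Moreover $\Lambda\in\End(H_n)$ is a complex linear combination of algebraic correspondences.
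\end{Proposition}

\begin{proof}
By Propositions~\ref{closed} and~\ref{structure}, Theorem~\ref{invariant} applies to $z$. Identify each $H_j^\vee$ with $H_j$ by the pairing. Tensor products, permutations and contractions are then induced by correspondences, so they preserve the span of the cycle classes. This proves the first assertion. The group $G$ preserves $L$ and the grading, so it fixes $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{numerical}]
We may assume that $L$ is very ample. Choose a flag as in Section 5. Polarized realizations exist by Example~\ref{betti}; take one for which $\sum_j\dim H_j$ is minimal. If $d\in\g_1$ were nonzero, $\omega_d$ would be a smaller one by Proposition~\ref{kahler}. Hence $\g_1=0$.

By Proposition~\ref{full}, the map $\CH^p(X)\otimes\CC\to(H_n^{2p})^G$ is surjective for all $p$. It takes intersection numbers to values of $\langle\,,\rangle$, because $\omega$ is a tensor functor. This pairing is perfect on $G$-invariants, since $G$ is reductive. It follows that
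\[
N^p(X)\otimes\CC\simeq(H_n^{2p})^G .
\]
Taking $G$-invariants in (a) proves (1). An element $\alpha$ as in (2) has a nonzero primitive class, which is fixed by $J$. Since $\epsilon_{2p}=(-1)^p$, condition (c) proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{obstruction}]
The implication (1)$\Rightarrow$(3) is classical \cite{Kl}. If (3) holds, an element of $\dd(X)$ both preserves and reverses parity, so (4) holds. Clearly (4) implies (5).

Assume (5), choose a flag, and take singular cohomology as the realization. The space $\g_1$ is the complexification of a rational Hodge structure, since it is the annihilator of a set of Hodge classes. By Proposition~\ref{structure}, this Hodge structure embeds in $\dd(X)$ and its elements have square zero. Thus $\g_1=0$. By Proposition~\ref{full}, $\Lambda$ is a complex linear combination of algebraic classes. Being rational, it is a rational linear combination of them. This proves (1).

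It remains to compare (2) and (3). If $h(X)$ is Kimura finite, the projector onto its even part induces the even K\"unneth projector. Conversely, let $\lambda$ be the rectangle with $\dim H^{\ev}(X)+1$ rows and $\dim H^{\odd}(X)+1$ columns. The Schur functor $\mathbb S_\lambda$ kills the super vector space $H^*(X)$, so $\mathbb S_\lambda h(X)=0$ by (P). Del Padrone and Mazza \cite{DM} prove that this vanishing, together with (3), implies that $h(X)$ is Kimura finite.
\end{proof}

\subsection{Examples}

\begin{Corollary}\label{threefold}
Assume \textup{(P)}. Then $B(X)$ holds and $h(X)$ is Kimura finite in each of the following cases:
\begin{enumerate}
\item $X$ has no cohomology in odd degrees;
\item $X$ is a threefold with $h^{3,0}(X)=0$.
\end{enumerate}
\end{Corollary}

\begin{proof}
In the first case $\dd(X)=0$. In the second case it is enough, by Proposition~\ref{full} and Theorem~\ref{obstruction}, to show that $\g_1=0$ for singular cohomology.

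The K\"unneth projectors of the surface $X_2$ are algebraic, so every $d\in\g_1$ vanishes on $H^*(X_2)$. Hence $dL=Ld=0$ on $H^*(X)$. As in the proof of Proposition~\ref{structure} (2), $d$ is determined by the values $\langle d\alpha,\alpha'\rangle$ on primitive elements, whose degrees must be $2$ and $3$. So $d$ vanishes on $H^1(X)$ and is determined by its restriction to $H^2(X)$. The same is true of $d^c$. For $\alpha\in H^2(X,\CC)$, Proposition~\ref{kahler} now gives
\[
\|d\alpha\|^2=(\Delta_d\alpha,\alpha)=\|d^c\alpha\|^2 .
\]

Suppose that $d$ has pure Hodge type. Then one of $d$ and $d^c$ has type $(a,1-a)$ with $a\ge1$. That operator kills $H^{2,0}$, since $h^{3,0}=0$, and therefore both do. So the common kernel of $\g_1$ in $H^2(X)$ is a rational Hodge substructure containing $H^{2,0}$ and all divisor classes. By the Lefschetz theorem on $(1,1)$-classes, it is the whole of $H^2(X)$. Hence $\g_1=0$ by Proposition~\ref{structure} (3).
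\end{proof}

\begin{Remark}
The Kimura--O'Sullivan conjecture implies (P). Theorem~\ref{obstruction} thus shows that, over $\CC$, this conjecture is equivalent to (P) together with the vanishing of $\dd(X)$ for all $X$. The relations that we have obtained for $d$ and $d^c$ are those of $\partial$ and $\overline\partial$ on the differential forms of a compact K\"ahler manifold. For this reason we expect that excluding nonzero $d$ in general will require more than positivity.
\end{Remark}

\end{document}
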